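\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,mathtools,hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{que}[thm]{Question}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\theoremstyle{definition}
\newtheorem{con}[thm]{Construction}

\newcommand{\III}{\mathrm{III}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Prob}{Prob}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Law}{Law}

\newcommand{\ssection}[1]{\par\bigskip{\scshape\centering #1\par}\medskip}
\newcounter{supersection}
\renewcommand{\thesupersection}{\Roman{supersection}}
\newcommand{\supersection}[1]{\refstepcounter{supersection}%
\addcontentsline{toc}{section}{\textbf{\thesupersection\quad #1}}%
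\par\bigskip{\Large\bfseries\thesupersection\quad #1\par}\medskip}

\title{Poisson boundaries of type $\mathrm{III}_0$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{37A40, 60J50, 37A20, 60B15}
\keywords{Poisson boundary, Krieger type, associated flow, entropy}

\begin{document}

\begin{abstract}
We show that the Poisson boundary of a random walk on a countable group can be of Krieger type $\III_0$, which settles a problem recorded by Avraham-Re'em and Bj\"orklund. Every countable group that has a nontrivial Poisson boundary at all has, for each $0\le\lambda\le1$, a symmetric fully supported random walk whose boundary is of type $\III_\lambda$. By a different construction, on a metabelian group, type $\III_0$ occurs even for a nondegenerate walk of finite entropy. We also show that finite entropy forces the associated flow to preserve a probability measure.
\end{abstract}

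\maketitle
\tableofcontents

\section{Introduction}

This paper concerns two invariants of a random walk on a countable group: its \textbf{Poisson boundary}, and the \textbf{Krieger type} of the action of the group on that boundary. A nontrivial Poisson boundary is ergodic and of type $\III$ \cite{K95}, so it is of type $\III_\lambda$ for a unique $\lambda\in[0,1]$. This parameter was computed for certain walks on free groups by Ramagge--Robertson \cite{RR} and Okayasu \cite{Ok}. Izumi, Neshveyev and Okayasu \cite{INO} computed it for all nondegenerate finitely supported walks on nonelementary hyperbolic groups, and found that it is never $0$. Bowen \cite{Bo} excluded type $\III_0$ for quasiconformal measures on the boundaries of these groups.

General stationary actions are more flexible. Avraham-Re'em and Bj\"orklund recently showed that a stationary action of type $\III_1$ gives rise to stationary actions of all types $\III_\lambda$. They record as a famous open problem the question whether type $\III_0$ ever occurs in a Poisson boundary \cite[\S5]{AB}.

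We answer this question affirmatively in two ways. First, no group presents an obstruction: if $G$ has any nontrivial Poisson boundary, then every type $\III_\lambda$, $0\le\lambda\le1$, is realized by a symmetric fully supported walk on $G$ (Theorem~\ref{mthm:all}). This covers all finitely generated groups that are not virtually nilpotent, so the theorem of \cite{INO} fails for general walks on each of the groups to which it applies. Second, type $\III_0$ is not an artifact of infinite entropy: it occurs for a nondegenerate walk of finite entropy on a metabelian group (Theorem~\ref{mthm:entropy}). Finite entropy does restrict the associated flow, which must then preserve a probability measure (Theorem~\ref{mthm:flow}).

Our first construction has a parallel in the structure theory of dissipative actions of Avraham-Re'em and Peterzil \cite{AP}. A free totally dissipative $G$-space is a translation space $W\times G$ \cite[Theorem~E]{AP}, and so it has an equivariant $G$-valued coordinate. We build the boundaries of Theorem~\ref{mthm:all} as limits of translation spaces, in which these coordinates remain asymptotically equivariant. The gluing weights prescribe the type, and the coordinates show that no bounded harmonic function is missed. The transversal of a dissipative skew product gives Theorem~\ref{mthm:flow}. For Theorem~\ref{mthm:entropy} we couple infinitely many lamplighter walks so that all of them drift, while their modular functions cancel.

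Several ingredients come from earlier work. The space in Theorem~\ref{mthm:all} is a rank-one space \cite{Da} and is the boundary of a time-dependent walk in the sense of Connes--Woods \cite{CW}. Lacunary product measures are the classical source of type $\III_0$ \cite{AW}. Switching elements are due to Frisch, Hartman, Tamuz and Vahidi Ferdowsi \cite{FHTV}, and Erschler--Kaimanovich \cite{EK} used them to obtain free boundary actions of all ICC groups. Our inductive choice of the step distribution descends from Kaimanovich--Vershik \cite{KV} and Rosenblatt \cite{Ro}; recovering a measure from averages of translates goes back to Jaworski \cite{J94} and Connell--Muchnik \cite{CM}. For lamp configurations as boundaries see \cite{KV,FS}, and for products of local fields see Brofferio \cite{Br}. The multiscale error correction in Section~\ref{sct:line} is in the style of G\'acs \cite{Ga}.

\section{Technical preliminaries}

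Let $G$ be a countable group with identity $e$. It is \textbf{ICC} if it is nontrivial and all its conjugacy classes other than $\{e\}$ are infinite. For $a\in\ell^1(G)$ put $\check a(g)=a(g^{-1})$. A measure $\mu\in\Prob(G)$ is \textbf{symmetric} if $\check\mu=\mu$, and \textbf{nondegenerate} if its support generates $G$ as a semigroup. For a finite signed measure $\sigma$ on a $G$-space we write $a*\sigma=\sum_ga(g)\,g\sigma$. The total variation norm is $\|\cdot\|$, so that $\|a*\sigma\|\le\|a\|\|\sigma\|$. Shannon entropy is denoted by $H$.

Let $(X,\nu)$ be an ergodic nonsingular $G$-space, with Radon--Nikodym cocycle $\nabla_g=d\nu\circ g/d\nu$. Its \textbf{ratio set} consists of those $r>0$ such that, for every set $E$ of positive measure and every $\eps>0$, there is $g\in G$ with $|\nabla_g-r|<\eps$ on a subset of $E\cap g^{-1}.E$ of positive measure. This is a closed subgroup of $\R_{>0}$. It depends only on the measure class, and it can be computed from the orbit relation restricted to any set of positive measure (see \cite{Sch}). The space is of \textbf{type $\III$} if it has no equivalent invariant $\sigma$-finite measure. It is then of type $\III_0$, $\III_\lambda$ ($0<\lambda<1$) or $\III_1$ according as the ratio set is $\{1\}$, $\lambda^{\Z}$ or $\R_{>0}$.

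The \textbf{Maharam extension} is the action $g.(x,t)=(g.x,t-\log\nabla_g(x))$ on $X\times\R$. Translation in $t$ induces the \textbf{associated flow} on its space of ergodic components.

For nondegenerate $\mu$, let $g_0,g_1,\dotsc$ be independent with law $\mu$, and put $w_n=g_0\dotsm g_{n-1}$. A function $u$ on $G$ is \textbf{harmonic} if $u(g)=\sum_hu(gh)\mu(h)$. The \textbf{Poisson boundary} is the essentially unique probability $G$-space $(X,\nu)$ with $\mu*\nu=\nu$ for which
\[\Pi f(g)\coloneqq\int f\,dg\nu\]
is an isometry of $L^\infty(X,\nu)$ onto the bounded harmonic functions. Stationary measures are quasi-invariant. Hence a stationary measure that is absolutely continuous with respect to an ergodic quasi-invariant measure is equivalent to it.

We use three known results.

\begin{prop}\label{prop:known}
Let $\mu\in\Prob(G)$ be nondegenerate.
\begin{enumerate}
\item The Poisson boundary is ergodic, and it is of type $\III$ unless it is trivial \textup{(\cite[Theorem~3.2.1]{K95}, \cite[Theorem~1.2]{AB})}.
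\item Let $N$ be the hyper-FC-centre of $G$, the smallest normal subgroup whose quotient is ICC or trivial. Every bounded harmonic function is constant on the cosets of $N$ \textup{(\cite{J04}; see also \cite{EK})}.
\item Suppose $H(\mu)<\infty$. Let $x=x(g_0,g_1,\dotsc)$ be a random point of a standard Borel $G$-space $X$ with $x(g_0,g_1,\dotsc)=g_0.x(g_1,g_2,\dotsc)$ a.s. If $H(w_n\mid x)=o(n)$, then $(X,\Law(x))$ is the Poisson boundary \textup{(\cite[Theorem~4.6]{K00})}.
\end{enumerate}
\end{prop}

\supersection{All types over a given group}

\section{The realization theorem}

\begin{mainthm}\label{mthm:all}
Let $G$ be a countable group that carries a nondegenerate measure with nontrivial Poisson boundary. For every $\lambda\in[0,1]$ there is a symmetric fully supported $\mu\in\Prob(G)$ whose Poisson boundary is of type $\III_\lambda$. If $G$ is ICC, the boundary action can be taken to be free.
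\end{mainthm}

By \cite{FHTV}, the hypothesis holds exactly when $G$ has an ICC quotient. For finitely generated $G$, this means that $G$ is not virtually nilpotent.

\section{Limits of translation spaces}

In this section $G$ is ICC. We first construct the space, and then find a walk whose boundary it is. The next lemma is from \cite{FHTV,EK}; a short proof is included in the Appendix.

\begin{lem}\label{lem:switch}
For every finite symmetric $Z\subset G$ there is $s\in G\setminus Z$ such that $s^{i}zs^{j}\notin Z\setminus\{e\}$ for all $z\in Z$ and $i,j\in\{-1,1\}$.
\end{lem}

Put $\eta_n=(n+1)^{-1/2}$, and fix numbers $r_n\in(0,1)$ such that
\begin{equation}\label{eq:diverge}
\sum\nolimits_{n\text{ odd}}b_n=\infty,\qquad\text{where }b_n\coloneqq r_n\eta_n/2.
\end{equation}
Fix a fully supported $\zeta\in\Prob(G)$ and finite sets $e\in Q_1\subseteq Q_2\subseteq\dotsm$ that exhaust $G$. Let $\zeta_n$ be $\zeta$ conditioned on $Q_n$.

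\begin{con}\label{con:steps}
We define finitely supported $\kappa_n\in\Prob(G)$ inductively. Write $\pi_n=\kappa_1*\dotsm*\kappa_n$, with $\pi_0=\delta_e$, and put $C_n=\supp\kappa_n$ and $K_n=\supp\pi_n$. Given $\pi_{n-1}$, let $D_n=K_{n-1}^{-1}Q_nK_{n-1}$, and choose $s_n$ by Lemma~\ref{lem:switch} for $Z=D_nD_n^{-1}$. Put
\[\sigma_n=\tfrac12\big(\delta_{s_n}+\delta_{s_n^{-1}}\big),\qquad\omega_n=\sigma_n*\check\pi_{n-1}*\zeta_n*\pi_{n-1}.\]
The support of $\omega_n$ is $s_nD_n\cup s_n^{-1}D_n$. It contains $s_n$ but not $e$. Give $e$ the weight $1$, and assign further weights as follows.
\begin{itemize}
\item For odd $n$, give each $c\in\supp\omega_n$ the largest integer power of $r_n$ that does not exceed $\eta_n\omega_n(c)$.
\item For even $n$, give $s_n$ the weight $r_n$.
\end{itemize}
Let $\kappa_n$ be the normalization of these weights.
\end{con}

Ratios of nonzero values of $\kappa_n$ lie in $r_n^{\Z}$, and
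\begin{equation}\label{eq:weights}
\kappa_n(e)\ge1-\eta_n\quad\text{and}\quad\kappa_n\ge b_n\omega_n\qquad\text{for odd }n.
\end{equation}
Moreover, multiplication is injective on $K_{n-1}\times C_n$. Indeed, if $kc=k'c'$ with $k\ne k'$, then $cc'^{-1}=k^{-1}k'$ is a nontrivial element of $K_{n-1}^{-1}K_{n-1}\subseteq D_n\subseteq Z$. If one of $c,c'$ equals $e$, this gives $s_n\in Z$. Otherwise it gives $s_n^izs_n^j\in Z\setminus\{e\}$ for some $z\in Z$. Both are excluded. By induction, multiplication is injective on $C_1\times\dotsm\times C_n$.

\begin{con}\label{con:space}
Let $(Y,\kappa)=\prod_{n\ge1}(C_n,\kappa_n)$. On the translation space $G\times Y$, identify $(g,y)$ with $(g',y')$ when
\[gy_1\dotsm y_n=g'y'_1\dotsm y'_n\quad\text{for all large }n.\]
Let $X$ be the set of classes, with the action $h.[g,y]=[hg,y]$.
\end{con}

We have divided by a countable Borel equivalence relation. By injectivity, each class meets each slice $\{g\}\times Y$ at most once. Enumerate $G$ and choose in each class the representative with the earliest $g$. This is a Borel transversal, so $X$ is a standard Borel $G$-space. The action is clearly free.

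We identify $y\in Y$ with $[e,y]$ and regard $\kappa$ as a measure on $X$. Then $X=G.Y$, and two points of $Y$ lie in the same orbit iff they differ in finitely many coordinates. This relation on $Y$ is nonsingular and ergodic for $\kappa$. Hence $\zeta*\kappa$ is quasi-invariant and ergodic, and its restriction to $Y$ is equivalent to $\kappa$.

Let $\kappa^{(n)}$ be $\kappa$ conditioned on $y_1=\dots=y_n=e$. From the definition of $X$,
\[\kappa^{(n-1)}=\kappa_n*\kappa^{(n)}\qquad\text{and}\qquad\kappa=\pi_n*\kappa^{(n)}.\]

\begin{prop}\label{prop:walk}
There is a symmetric fully supported $\mu\in\Prob(G)$ whose Poisson boundary is $X$, with a measure equivalent to $\zeta*\kappa$.
\end{prop}

\ssection{Proofs}

The space $X$ is the limit of the translation spaces $G\times\prod_{m>n}C_m$. The first lemma uses their $G$-coordinates.

\begin{lem}\label{lem:coordinate}
For every $a\in\ell^1(G)$ we have $\limsup_n\|a*\pi_n\|\le\|a*\kappa\|$.
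\end{lem}

\begin{proof}
Put $\gamma_n(x)=gy_1\dotsm y_n$, where $(g,y)$ is the chosen representative of $x$. For any other representative the same formula holds for all large $n$. Hence $\|(\gamma_n)_*(g\kappa)-\delta_g*\pi_n\|\to0$ for each $g$, and so $\|(\gamma_n)_*(a*\kappa)-a*\pi_n\|\to0$. Pushing forward does not increase the norm.
\end{proof}

\begin{lem}\label{lem:reset}
For every $n\ge0$, $\alpha\in\Prob(G)$ and $\eps>0$, there is $\theta\in\Prob(G)$ such that $\pi_n*\theta$ is symmetric and $\|\theta*\alpha*\kappa-\kappa^{(n)}\|<\eps$.
\end{lem}

\begin{proof}
We may assume that $\alpha$ is finitely supported. Then there is a constant $C$ with $\alpha\le C\zeta_m$ for all large $m$. For large odd $m$ put
\[\theta_m=\kappa_{n+1}*\dotsm*\kappa_{m-1}*\sigma_m*\check\pi_{m-1},\qquad
\omega'_m=\sigma_m*\check\pi_{m-1}*\alpha*\pi_{m-1}.\]
The measure $\pi_n*\theta_m=\pi_{m-1}*\sigma_m*\check\pi_{m-1}$ is symmetric. By \eqref{eq:weights} we have $\omega'_m\le C\omega_m\le(C/b_m)\kappa_m$ and $\|\kappa-\pi_{m-1}*\kappa^{(m)}\|\le2\eta_m$. Thus $\theta_m*\alpha*\kappa$ is within $2\eta_m$ of
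\[\kappa_{n+1}*\dotsm*\kappa_{m-1}*\omega'_m*\kappa^{(m)}=f_m\cdot\kappa^{(n)},\qquad f_m(y)\coloneqq\frac{\omega'_m(y_m)}{\kappa_m(y_m)}.\]
Under $\kappa^{(n)}$ the functions $f_m$ are independent, with mean $1$ and variance at most $C/b_m$.

For a finite set $M$ of large odd indices, put $b(M)=\sum_{m\in M}b_m$ and $\theta=b(M)^{-1}\sum_{m\in M}b_m\theta_m$. The corresponding average of the $f_m$ has variance at most $C/b(M)$. Therefore
\[\|\theta*\alpha*\kappa-\kappa^{(n)}\|\le2\max\nolimits_{m\in M}\eta_m+\sqrt{C/b(M)},\]
which can be made smaller than $\eps$ by \eqref{eq:diverge}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:walk}]
Fix a dense sequence $a_1,a_2,\dotsc$ in $\ell^1(G)$.

\subsubsection*{Step 1} (the step distribution).
We choose symmetric fully supported measures $\beta_1,\beta_2,\dotsc\in\Prob(G)$. When $\beta_1,\dots,\beta_n$ have been chosen ($n\ge0$), put
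\[\mu_n=\sum_{i=1}^n2^{-i}\beta_i,\qquad\alpha_n=2^{-n}\sum_{j\ge0}\mu_n^{*j}\in\Prob(G),\qquad\nu_n=\alpha_n*\kappa.\]
We require of $\beta_{n+1}$ that
\begin{align}
\|\beta_{n+1}*\nu_n-\kappa\|&<2^{-n},\label{eq:first}\\
\|a_i*\alpha_j*\beta_{n+1}\|&<\|a_i*\nu_j\|+2^{-n}\qquad(i,j\le n).\label{eq:second}
\end{align}
By Lemma~\ref{lem:coordinate}, for $N$ large every measure $\pi_N*\theta$ with $\theta\in\Prob(G)$ satisfies \eqref{eq:second}. By Lemma~\ref{lem:reset}, one of these is symmetric and satisfies \eqref{eq:first}. Mixing in a small multiple of $\zeta+\check\zeta$ gives full support. Let $\mu=\sum_{i\ge1}2^{-i}\beta_i$.

\subsubsection*{Step 2} (the stationary measure).
We have $(\delta_e-\mu_n)*\nu_n=2^{-n}\kappa$. Consequently
\[(\delta_e-\mu_{n+1})*(\nu_{n+1}-\nu_n)=2^{-n-1}(\beta_{n+1}*\nu_n-\kappa),\]
that is, $\nu_{n+1}-\nu_n=\alpha_{n+1}*(\beta_{n+1}*\nu_n-\kappa)$. By \eqref{eq:first}, the $\nu_n$ converge in norm to a probability measure $\nu\ll\zeta*\kappa$, and $\mu*\nu=\nu$. By ergodicity, $\nu\sim\zeta*\kappa$.

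\subsubsection*{Step 3} ($\Pi$ is isometric).
Applying Lemma~\ref{lem:reset} to $\alpha_j$ with $j$ large, we see that each $g\kappa^{(n)}$ lies in the norm-closed convex hull of the translates of $\nu$. Thus $|\int f\,dg\kappa^{(n)}|\le\|\Pi f\|_\infty$ for $f\in L^\infty(X,\nu)$. Fix $h\in G$. For $g\in hK_n$, these integrals are the values of the conditional expectation of $y\mapsto f(h.y)$ given $y_1,\dots,y_n$. By martingale convergence, $|f|\le\|\Pi f\|_\infty$ a.e.\ on $h.Y$, and hence a.e.\ on $X$.

\subsubsection*{Step 4} ($\Pi$ is onto).
Let $u$ be bounded and harmonic, so that $\langle a*\mu,u\rangle=\langle a,u\rangle$ for all $a\in\ell^1(G)$. The measure $\bar\beta_n=2^n(\mu-\mu_n)$ is a convex combination of the $\beta_m$ with $m>n$, and
\[\alpha_n*(\delta_e-\mu)=2^{-n}(\delta_e-\alpha_n*\bar\beta_n).\]
Therefore $\langle a_i,u\rangle=\langle a_i*\alpha_n*\bar\beta_n,u\rangle$. For $n\ge i$, \eqref{eq:second} gives
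\[|\langle a_i,u\rangle|\le\|u\|_\infty\big(\|a_i*\nu_n\|+2^{-n}\big).\]
Letting $n\to\infty$ and using density, $|\langle a,u\rangle|\le\|u\|_\infty\|a*\nu\|$ for all $a\in\ell^1(G)$. So $a*\nu\mapsto\langle a,u\rangle$ is a well-defined bounded functional on a subspace of $L^1(X,\nu)$. By the Hahn--Banach theorem it is given by some $f\in L^\infty(X,\nu)$. Taking $a=\delta_g$ gives $u=\Pi f$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mthm:all}]
Let $N$ be the hyper-FC-centre. By Proposition~\ref{prop:known}(2), $G/N$ is ICC, and a fully supported measure on $G$ has the same boundary as its image on $G/N$. A symmetric fully supported measure on $G/N$ has a lift with the same properties. We may therefore assume that $G$ is ICC. Choose:
\begin{itemize}
\item for $\lambda=0$, $r_n=2^{-2^{i_n}}$, where the integers $i_n\ge0$ increase to infinity so slowly that $r_n\ge1/(2\sqrt n)$;
\item for $0<\lambda<1$, $r_n=\lambda$;
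\item for $\lambda=1$, $r_n=1/3$ if $4\mid n$, and $r_n=1/2$ otherwise.
\end{itemize}
Condition \eqref{eq:diverge} holds in each case. By Propositions~\ref{prop:walk} and \ref{prop:known}(1), $X$ is a Poisson boundary of type $\III$. We compute its ratio set on $(Y,\kappa)$, where the cocycle from $y$ to $y'$ is $\prod_n\kappa_n(y'_n)/\kappa_n(y_n)$.

If $\lambda=0$, then on the cylinder $\{y_1=\dots=y_{n-1}=e\}$ the cocycle takes values in $r_n^{\Z}$. Since $r_n\to0$, the ratio set is $\{1\}$.

Suppose that $r_n=r$ for infinitely many even $n$. Changing $y_n$ from $e$ to $s_n$ then has derivative $r$. Let $E\subseteq Y$ have positive measure. Approximating $E$ by finite unions of cylinders, we see that the measure of the set of $y\in E$ that have $y_n=e$ and stay in $E$ after this change tends to $\kappa(E)/(1+r)$ along these $n$. Hence $r$ lies in the ratio set. For $0<\lambda<1$ the cocycle takes values in $\lambda^{\Z}$, so the ratio set is $\lambda^{\Z}$. For $\lambda=1$ it contains $1/2$ and $1/3$, so it is $\R_{>0}$.
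\end{proof}

\supersection{Walks of finite entropy}

\section{A metabelian example}

For a finite vector space $F$ over $\mathbb{F}_2$, let $F((t))$ be the locally compact group of Laurent series $\sum_{y\ge y_0}x_yt^y$ with coefficients in $F$. We call the exponents $y\in\Z$ \textbf{sites}. Let $m_b$ be the Haar probability measure of the compact open subgroup $t^{-b}F[[t]]$.

\begin{con}\label{con:group}
For $k\ge1$ let $F_k$ have dimension $2^k$ over $\mathbb{F}_2$. Put
\[V=\bigoplus_{k\ge1}F_k[t,t^{-1}],\qquad A=\Big\{a\in\bigoplus_{k\ge1}\Z:\sum\nolimits_k2^ka_k=0\Big\},\qquad\Gamma=V\rtimes A,\]
where $a$ multiplies the $k$th summand of $V$ by $t^{a_k}$. The countable metabelian group $\Gamma$ acts on $\prod_kF_k((t))$ by $(v,a).x=(v_k+t^{a_k}x_k)_k$.
\end{con}

\begin{mainthm}\label{mthm:entropy}
There is a nondegenerate $\mu\in\Prob(\Gamma)$ with $H(\mu)<\infty$ whose Poisson boundary is of type $\III_0$.
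\end{mainthm}

The walk will be a lamplighter walk with positive drift on each of the lines $k=1,2,\dotsc$. We need its limit configuration on the $k$th line to be absolutely continuous, and nearly to have a density with values in a single coset of $|F_k|^{\Z}$. Randomizing every lamp that the walk passes would give absolute continuity, but the entropies would not be summable over $k$. The next section achieves both properties with arbitrarily little entropy.

\section{Lamps on one line}\label{sct:line}

\begin{prop}\label{prop:line}
Let $F\ne0$ be a finite vector space over $\mathbb{F}_2$, and let $0<\eta<1$. For every sufficiently small $\eps>0$ there are an integer $T\ge1$ and a random element $\xi$ of $F[t,t^{-1}]$ with
\[H(\xi)\le\eta,\qquad\PP(\xi\ne0)\le\eta,\qquad F+Ft\subseteq\supp\Law(\xi),\]
and with the following property. Let $S=(S_j)_{j\ge0}$ be any random walk on $\Z$ from $0$ whose steps lie in $[-2,2]$ and have mean $\eps$. Let $\xi_0,\xi_1,\dotsc$ be independent copies of $\xi$, independent of $S$. Then $x^{(n)}=\sum_{j<n}t^{S_j}\xi_j$ converges a.s.\ to some $x\in F((t))$, and:
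\begin{enumerate}
\item $\Law(x\mid S)$ is a.s.\ absolutely continuous with respect to Haar measure;
\item $\E\big\|\Law(x\mid S)-\frac1T\sum_{b=1}^Tm_b\big\|\le\eta$;
\item $H(x^{(n)}\mid x)=o(n)$.
\end{enumerate}
\end{prop}

\ssection{Proofs}

\begin{proof}[Proof of Proposition~\ref{prop:line}]
In Steps 1--3, asymptotic notation refers to $\eps\to0$ with $F$ and $\eta$ fixed. All estimates there are uniform in the step distribution of $S$. Put
\[T=T_0=3\lceil\eps^{-4}\rceil,\qquad T_{i+1}=T_i^2,\qquad L_i=\lceil2\eps T_i\rceil\le3\eps T_i.\]
We use Hoeffding's inequality in the form $\PP(|S_n-\eps n|\ge z)\le2\exp(-z^2/8n)$.

\subsubsection*{Step 1} (the law of $\xi$).
Let $\delta=\eta/7$. Choose a convex $C^2$ function $\Lambda$ on $\R$ that is affine on $(-\infty,0]$, equals $-\log s$ on $[\delta,1-\delta]$, and vanishes on $[1,\infty)$. This is possible because the tangent to $-\log s$ at $1-\delta$ meets the axis before $1$. The function $\psi=\Lambda''$ is continuous and nonnegative, and it vanishes outside $(0,1)$.

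We choose a random finite subspace of $F[t,t^{-1}]$ as follows, and let $\xi$ be a uniform element of it.
\begin{itemize}
\item For $1\le\ell\le T$, with probability $\eps T^{-2}\psi(\ell/T)$ take the \textbf{sweep of reach $\ell$}. This is the space of all elements supported in the window $[-\ell,3T]$.
\item For $i\ge0$, with probability $(\log T_i)^2/T_i$ take the \textbf{patch of order $i$}. This is a fixed space $P_i$ of elements supported in the window $[0,L_i)$.
\item With the remaining probability take $\{0\}$.
\end{itemize}
Here $P_0$ consists of all elements supported in its window. For $i\ge1$ put $d_i=26T_{i-1}$. We require that $P_i$ project onto $F^E$ for every set $E$ of at most $d_i$ sites of its window, and that $|P_i|\le|F|^{d_i\lceil\log_2L_i\rceil}$. Such spaces are standard (cf.\ \cite{ABI}): identify the sites with distinct elements of the field of order $2^{\lceil\log_2L_i\rceil}$, evaluate at them the polynomials of degree less than $d_i$, take traces to $\mathbb{F}_2$, and tensor with $F$.

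The probability of choosing a nonzero subspace tends to $0$, and so does the entropy of the choice. The expected logarithm of the size of the subspace is
\[O\Big(\eps+\eps(\log T)^2+\sum\nolimits_{i\ge1}(\log T_i)^3/T_{i-1}\Big)=o(1).\]
This gives the three stated properties of $\xi$.

The subspace chosen at time $j$, and its window, will be understood as shifted by $S_j$. Since $\xi$ is supported in $[-T,\infty)$ and $S_j\to\infty$, the limit $x$ exists. Given $S$ and all the chosen subspaces, $x$ is Haar distributed on their closed span $W$, which is a compact group. Call a site $y$ \textbf{filled} if $Ft^y\subseteq W$. All sites in the window of a sweep or of a patch of order $0$ are filled. For $i\ge1$ we have the following rule.

\smallskip
\emph{If the window of a patch of order $i$ has at most $d_i$ unfilled sites, then it has none.}
\smallskip

\noindent Indeed, the patch has an element with any prescribed coefficients at the unfilled sites, and its coefficients at the filled sites can be removed within $W$.

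\subsubsection*{Step 2} (all distant sites are filled).
The \textbf{block} $(i,a)$, for $i,a\ge0$, is the time interval $[aT_i,(a+1)T_i)$. Its \textbf{track} is the set of sites $y$ with $S_{aT_i}\le y<S_{(a+1)T_i}$, which has at most $2T_i$ elements. A block with $a\ge1$ is \textbf{good} if the following conditions hold, and \textbf{bad} otherwise.
\begin{enumerate}
\item[(G1)] $|S_v-S_u-\eps(v-u)|\le\eps T_i/4$ for all $u,v\in[(a-1)T_i,(a+3)T_i]$.
\item[(G2)] A patch of order $i$ is chosen during the middle third of the block $(i,a-1)$.
\item[(G3)] If $i\ge1$, at most $12$ of the blocks $(i-1,a')$ with $a'\ge1$ that lie in $[(a-1)T_i,(a+3)T_i)$ are bad.
\end{enumerate}

We claim that the track of a good block is filled. Let $u$ be a time as in (G2). By (G1),
\[S_{(a-1)T_i}\le S_u\le S_{aT_i}\qquad\text{and}\qquad S_{(a+1)T_i}\le S_u+L_i\le S_{(a+3)T_i}.\]
So the window of this patch contains the track, which proves the claim for $i=0$. For $i\ge1$, the window is covered by the tracks of the blocks $(i-1,a')$ lying in $[(a-1)T_i,(a+3)T_i)$. By induction all of these tracks are filled, except those of at most $12$ bad blocks and possibly that of $(i-1,0)$. This leaves at most $26T_{i-1}=d_i$ unfilled sites in the window, and the rule of Step 1 proves the claim.

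Next we show that each block $(i,a)$ is bad with probability at most $T_i^{-4}$. Since $\eps^2T_i\ge\sqrt{T_i}$, the probability that (G1) or (G2) fails is at most
\[2(4T_i+1)^2\exp\big(-\sqrt{T_i}/512\big)+\exp\big(-(\log T_i)^2/3\big)\le\tfrac12T_i^{-4}\]
for small $\eps$. By induction on $i$, the goodness of $(i,a)$ depends only on the steps of $S$ and the subspaces chosen at times in $[(a-2)T_i,(a+4)T_i)$. Hence blocks of the same order whose indices are distinct and congruent modulo $6$ are good or bad independently. If (G3) fails, then three such blocks, among at most $4T_{i-1}$, are bad. By induction this has probability at most
\[(4T_{i-1})^3\,T_{i-1}^{-12}=64T_{i-1}^{-9}\le\tfrac12T_i^{-4}.\]

The blocks $(i,a)$ with $i\ge0$ and $1\le a<T_i$ partition the times $[T,\infty)$. The expected number of bad ones among them is at most $\sum_iT_i^{-3}=o(1)$. So a.s.\ only finitely many are bad, and all sufficiently large sites are filled. Then $W$ is open, which proves (1). Since $S_T\le2T$, we also see that the event
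\[\mathcal{F}=\{\text{all sites }y\ge2T\text{ are filled}\}\]
has probability $1-o(1)$.

\subsubsection*{Step 3} (the left edge is almost uniform).
Let $\mathcal{E}$ be the event that $|S_j-\eps j|\le\eps(T+\eps j)$ for all $j$. Its complement has probability at most
\[\sum\nolimits_{j\ge1}2\exp\big(-\eps^3T/4-\eps^4j/8\big)=o(1).\]
Let $-b$ be the leftmost site in the window of any sweep. Fix a path $S$ in $\mathcal{E}$ and an integer $y$ with $s\coloneqq y/T\in[\delta,1-\delta]$. Let $c_j$ be the probability of a sweep of reach exactly $y+S_j$, and $c_j^+$ the probability of a sweep of larger reach. Then
\[c_j=\frac{\eps}{T^2}\,\psi\Big(s+\frac{S_j}T\Big),\qquad c_j^+=\frac{\eps}{T}\Big(-\Lambda'\Big(s+\frac{S_j}T\Big)+o(1)\Big).\]
Both vanish once $\eps j/T\ge2$, and until then $|S_j/T-\eps j/T|\le3\eps$. Comparing with Riemann sums of mesh $\eps/T$ we get, uniformly in $y$ and $S$,
\[T\sum\nolimits_jc_j=-\Lambda'(s)+o(1)=\frac1s+o(1),\qquad\sum\nolimits_jc_j^+=\Lambda(s)+o(1)=-\log s+o(1).\]
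Therefore
\begin{align*}
\PP(b=y\mid S)&=\prod\nolimits_j(1-c_j^+)-\prod\nolimits_j(1-c_j^+-c_j)\\
&\ge\prod\nolimits_j(1-c_j^+)\cdot\Big(1-\prod\nolimits_j(1-c_j)\Big)=\frac{1+o(1)}T,
\end{align*}
and this is at least $(1-\delta)/T$ for small $\eps$.

Suppose that $\mathcal{E}$ and $\mathcal{F}$ occur and that $\delta T\le b\le(1-\delta)T$. The sweep that attains $-b$ fills $[-b,2T]$. No patch reaches to the left of $-b$, because $S_j\ge-\eps T$ for all $j$. Hence $W=t^{-b}F[[t]]$. On $\mathcal{E}$, the measures $\Law(x\mid S)$ and $\frac1T\sum_{y=1}^Tm_y$ thus have a common part of mass at least $1-3\delta-1/T-\PP(\mathcal{F}^{\mathrm c}\mid S)$. The expectation in (2) is then at most $6\delta+o(1)$, which is less than $\eta$ for small $\eps$.

\subsubsection*{Step 4} (conditional entropy).
Now fix $\eps$ and let $n\to\infty$. Put
\[U_n=\min\nolimits_{j\ge n}S_j-T,\qquad M_n=\max\nolimits_{j\le n}S_j+\lceil\sqrt n\rceil.\]
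Since $\min_jS_j$ is integrable, $\E(M_n-U_n)=O(\sqrt n)$ and $H(U_n,M_n)=O(\log n)$. Let $\xi'_j$ equal $\xi_j$ if the degree of $\xi_j$ exceeds $\sqrt n$, and $0$ otherwise. Then $H(\xi'_0)\to0$ because $H(\xi)<\infty$, and $\PP(\xi'_0\ne0)=O(n^{-1/2}(\log n)^2)$.

To the left of $U_n$, the configuration $x^{(n)}$ agrees with $x$. To the right of $M_n$ it agrees with $\sum_{j<n}t^{S_j}\xi'_j$, whose entropy is at most
\[n\big(H(\xi'_0)+\PP(\xi'_0\ne0)\log(4n+1)\big)=o(n).\]
Given $U_n$ and $M_n$, the remaining coefficients have conditional entropy at most $\E(M_n-U_n+1)\log|F|=o(n)$. This proves (3).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mthm:entropy}]
Apply Proposition~\ref{prop:line} to $F_k$ and $\eta=2^{-k}$, with some sufficiently small $\eps_k<4^{-k}$. Denote the resulting objects by $T^{(k)}$ and $\xi^k$.

\subsubsection*{Step 1} (the walk).
Let $e_k$ be the standard basis of $\bigoplus_k\Z$. The elements $z_k=2e_k-e_{k+1}$ generate $A$. Put $p_0=0$ and $p_k=(p_{k-1}+\eps_k)/2$. Then $0<p_k<2^{-k}$ for $k\ge1$, and $\sum_kp_k=\sum_k\eps_k<1/3$. Let $\tau\in A$ equal $z_k$ with probability $2p_k$, equal $-z_k$ with probability $p_k$, and equal $0$ otherwise. Its $k$th coordinate $\tau^k$ lies in $[-2,2]$, and
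\[\E\tau^k=2p_k-p_{k-1}=\eps_k,\qquad H(\tau^k)=O(k2^{-k}).\]
Thus every coordinate has positive mean, although $\sum_k2^k\tau^k=0$ always. There is no conflict, since $\sum_k2^k\E|\tau^k|=\infty$.

Take $\tau,\xi^1,\xi^2,\dotsc$ independent. Almost surely only finitely many $\xi^k$ are nonzero, so $((\xi^k)_k,\tau)$ is a random element of $\Gamma$. Let $\mu$ be its law. Then
\[H(\mu)\le\sum\nolimits_k\big(H(\xi^k)+H(\tau^k)\big)<\infty.\]
The support of $\mu$ contains the elements $\pm z_k$ of $A$ and the subgroups $F_k+F_kt$ of $V$. These generate $\Gamma$ as a semigroup.

\subsubsection*{Step 2} (the boundary).
The $k$th component of $w_n$ is a pair $(x_k^{(n)},S_n^k)$ as in Proposition~\ref{prop:line}. Hence $x=\lim_nw_n.0$ exists in $\prod_kF_k((t))$, and it satisfies the equivariance in Proposition~\ref{prop:known}(3). For every $K$,
\[H(w_n\mid x)\le\sum_{k\le K}\big(H(x_k^{(n)}\mid x_k)+\log(4n+1)\big)+n\sum_{k>K}\big(H(\xi^k)+H(\tau^k)\big).\]
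By Proposition~\ref{prop:line}(3), $H(w_n\mid x)=o(n)$. So $\prod_kF_k((t))$, with $\nu=\Law(x)$, is the Poisson boundary.

\subsubsection*{Step 3} (the measure class).
Let $\Sigma_{k,b}$ be the set of series in $F_k((t))$ whose leftmost nonzero coefficient is at the site $-b$. Define a probability measure $\rho_k$ by a strictly positive density $f_k$ with respect to Haar measure, as follows. On $\Sigma_{k,b}$ with $1\le b\le T^{(k)}$, let $f_k=c_k|F_k|^{-b}$, where $c_k$ is a normalizing constant; these sets then have equal mass. On each remaining $\Sigma_{k,b}$, let $f_k/c_k$ be an integer power of $|F_k|$, chosen so small that the remaining sets have total mass at most $2^{-k}$. Then
\[\Big\|\rho_k-\frac1{T^{(k)}}\sum_{b=1}^{T^{(k)}}m_b\Big\|\le\frac2{|F_k|}+2^{1-k}.\]

Put $\rho=\bigotimes_k\rho_k$. Given the projection of the whole walk to $A$, the $x_k$ are independent, with laws $\rho'_k=\Law(x_k\mid S^k)$. By Proposition~\ref{prop:line}(1) and (2), almost surely $\rho'_k\ll\rho_k$ for all $k$ and $\sum_k\|\rho'_k-\rho_k\|<\infty$. Then $\bigotimes_k\rho'_k$ is the norm limit of the measures $\bigotimes_{k\le K}\rho'_k\otimes\bigotimes_{k>K}\rho_k\ll\rho$. Averaging gives $\nu\ll\rho$.

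Each element of $\Gamma$ moves finitely many coordinates and rescales their Haar measures, so $\rho$ is quasi-invariant. Since $F_k[t,t^{-1}]$ is dense in $F_k((t))$, a $V$-invariant function is essentially independent of any finite set of coordinates. By the zero--one law, $\rho$ is ergodic. Hence $\nu\sim\rho$. In particular the boundary is nontrivial, and it is of type $\III$ by Proposition~\ref{prop:known}(1).

\subsubsection*{Step 4} (the ratio set).
For $g=(v,a)\in\Gamma$, the definition of $A$ gives $\prod_k|F_k|^{-a_k}=2^{-\sum_k2^ka_k}=1$. The cocycle of $\rho$ is therefore the finite product
\[\nabla_g(x)=\prod_k|F_k|^{-a_k}\frac{f_k((g.x)_k)}{f_k(x_k)}=\prod_k\frac{f_k((g.x)_k)}{f_k(x_k)}.\]
In the last product the $k$th factor lies in $|F_k|^{\Z}$, which is contained in $|F_K|^{\Z}$ when $k\ge K$. The set $E_K=\{x:x_k\in\Sigma_{k,1}\text{ for all }k<K\}$ has positive measure. If $x$ and $g.x$ both lie in $E_K$, the factors with $k<K$ equal $1$. So the ratio set is contained in $|F_K|^{\Z}$ for every $K$, and it equals $\{1\}$.
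\end{proof}

\section{The associated flow}

Although finite entropy allows type $\III_0$, it restricts which actions of this type can occur.

\begin{mainthm}\label{mthm:flow}
Let $\mu$ be a nondegenerate measure of finite entropy on a countable group. If its Poisson boundary $(X,\nu)$ is nontrivial, then the associated flow has an invariant probability measure in its measure class.
\end{mainthm}

\begin{proof}
Let $(\Omega,\PP)=(G,\mu)^{\Z}$, with the shift $R$. Let $x(\omega)\in X$ be the boundary point of the walk with increments $\omega_0,\omega_1,\dotsc$, so that $x(R\omega)=\omega_0^{-1}.x(\omega)$. Put
\[\varphi(\omega)=\log\nabla_{\omega_0^{-1}}(x(\omega))=\log\frac{d\omega_0\nu}{d\nu}(x(\omega)).\]
Stationarity gives $\varphi\le-\log\mu(\omega_0)$. Given $\omega_0$, the law of $x$ is $\omega_0\nu$, so $\E\exp(-\varphi)=1$. Thus $\varphi$ is integrable. Since $\nu$ is not invariant, Jensen's inequality gives $\E\varphi>0$.

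The skew product $\widetilde R(\omega,t)=(R\omega,t-\varphi(\omega))$ preserves $\PP\otimes dt$ and commutes with translation in $t$. By the ergodic theorem, the height of $\widetilde R^n(\omega,t)$ tends to $\mp\infty$ as $n\to\pm\infty$. So $\widetilde R$ is totally dissipative. A transversal is the set $D$ of points of nonnegative height all of whose forward iterates have negative height. As $D\subseteq\{0\le t<\varphi(\omega)\}$, it has finite measure.

Let $\Phi(\omega,t)$ be the ergodic component of $(x(\omega),t)$ in the Maharam extension. The map $\Phi$ is $\widetilde R$-invariant and intertwines translation with the associated flow. It therefore pushes $(\PP\otimes dt)|_D$ to a finite measure in the class of that flow. An $\widetilde R$-invariant set meets all transversals in sets of equal measure, and every translate of $D$ is a transversal. Hence this finite measure is invariant under the flow.
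\end{proof}

\section{Concluding remarks}

The two constructions have different limitations. We have no control of the entropy or the moments of the measures in Theorem~\ref{mthm:all}. In Theorem~\ref{mthm:entropy} the measure is not symmetric and the group is not finitely generated; the cancellation of the modular functions uses all of the infinitely many lines. In view of \cite{INO}, the following case is the natural one to consider next, and we leave it open.

\begin{que}
Can the Poisson boundary of a nondegenerate finitely supported random walk be of type $\III_0$?
\end{que}

\section*{Appendix: switching elements}

\begin{proof}[Proof of Lemma~\ref{lem:switch}]
Call a subset of $G$ \emph{small} if it is covered by finitely many cosets of subgroups of infinite index. By Neumann's lemma \cite{Ne}, $G$ is not small. Since $G$ is ICC, finite sets are small, and for $y\ne e$ the solutions $s$ of $szs^{-1}=y$, or of $s^{-1}zs=y$, form a small set. If $szs=y$, then $sz$ commutes with $(sz)^2=yz$. This confines $s$ to a small set unless $(sz)^2=e$. The equation $s^{-1}zs^{-1}=y$ reduces to the previous one by inversion. Hence there is a small set $E\supseteq Z$ such that every $s\notin E$ is as required, unless $(sz)^2=e$ for some $z\in Z$.

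Fix distinct $a_0,\dots,a_{|Z|}\in G$. Suppose $(a_iuz)^2=(a_juz)^2=e$ with $i\ne j$. Then $v=uz$ satisfies $va_iv=a_i^{-1}$ and $va_jv=a_j^{-1}$, so $va_ia_j^{-1}v^{-1}=a_i^{-1}a_j$. This confines $u$ to a small set. Choose $u$ outside these finitely many small sets and outside $\bigcup_ia_i^{-1}E$. Each $z\in Z$ then rules out at most one of the $|Z|+1$ elements $a_iu$, and a remaining one is the required $s$.
\end{proof}

\end{document}
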